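\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage{times}

\title{Singular adic algebras with free first Hochschild cohomology and prescribed link}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[equation]{Definition}
\newtheorem{rem}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\Der}{\operatorname{Der}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\begin{abstract}
The Lipman--Zariski problem asks whether a complex singularity whose complete local ring $A$ has free first Hochschild cohomology must be smooth. A counterexample was recently announced. We show that counterexamples exist with prescribed topology and in families. Every Seifert fibered homology sphere with $s\ge 7$ singular fibers is the link of a normal surface singularity with $\HH^1(A|\CC;A)\cong A^2$, and such singularities have at least $s-4$ moduli. The link of a weighted homogeneous surface singularity is finitely covered by the link of a counterexample if and only if the singularity is not log canonical. We also construct a non-Gorenstein $A$ whose first Hochschild cohomology has finite injective dimension and is not free.
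\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction}

We work over $\CC$. Let $(X,0)$ be the germ of a reduced complex space, let $T_X$ be its tangent sheaf, and let $(A,\m)$ be its complete local ring. This paper is concerned with the question of how much the Hochschild cohomology of the adic algebra $A$ knows about the singularity.

Shaul proved in \cite{Sh1,Sh2} that the discrete Hochschild cohomology $\HH^n(A|\CC;A)$ agrees with the topological one. He used this to compute it for a power series ring, where it is the exterior algebra of the free module $\HH^1$. For algebras of finite type, Avramov and Iyengar \cite{AI} proved converses, which deduce smoothness from gaps in Hochschild cohomology. The oldest proposed converse involves degree one alone. Since $\HH^1(A|\CC;A)=\Der_{\CC}(A)$, the assertion
\begin{equation}\label{eqn-lz}
\HH^1(A|\CC;A)\ \text{is free}\quad\Longrightarrow\quad A\ \text{is a power series ring}
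\end{equation}
is the Lipman--Zariski conjecture \cite{Li}.

By \cite{Li,SS,Fl}, the essential case of \eqref{eqn-lz} is that of a normal surface. The implication holds for graded rings \cite{Ho}, for complete intersections \cite{Ka}, for log canonical singularities \cite{Dr,GK}, and for surface singularities of small geometric genus \cite{BG}. Corr\^ea \cite{Co} proves it when a primitive derivation defines a foliation without dicritical exceptional components.

In September 2026 a preprint of OpenAI \cite{OA} announced a singular normal affine surface with free tangent sheaf. The bare failure of \eqref{eqn-lz} is therefore not claimed here as new. We know that preprint only through its announced statement, and our proofs do not use it.

Our subject is the extent of the failure. Log canonicity of a normal surface singularity can be read off its oriented link, so for certain links \eqref{eqn-lz} holds for every analytic structure. It is natural to ask which links have this property. The first main result says that among Seifert fibered homology spheres it is exceptional.

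\begin{thm}\label{thm-intro-spheres}
Let $\Sigma$ be a Seifert fibered integral homology sphere with $s$ singular fibers. Assume that one of the following holds:
\begin{enumerate}
\item $s\ge 7$;
\item at least four of the singular fibers have order $\ge 20$, and none has order $2$.
\end{enumerate}
Then $\Sigma$, suitably oriented, is the link of a normal surface singularity whose complete local ring satisfies
\[
\HH^1(A|\CC;A)\cong A^2 .
\]
There are pairwise non-isomorphic such $\CC$-algebras indexed by a dense open subset of $\CC^{s-4}$.
\end{thm}

This is Corollary \ref{cor-spheres} below. Each of these manifolds is also the link of a graded complete intersection, for which \eqref{eqn-lz} is a theorem.

If finite covers are allowed, the question has a complete answer for weighted homogeneous links. In this class we obtain a converse to the theorem of Druel and Graf--Kov\'acs.

\begin{thm}\label{thm-intro-virtual}
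Let $\Sigma$ be the oriented link of a weighted homogeneous normal surface singularity $V$. The following are equivalent:
\begin{enumerate}
\item $V$ is log canonical;
\item the implication \eqref{eqn-lz} holds for every normal surface germ whose oriented link is a finite cover of $\Sigma$.
\end{enumerate}
\end{thm}

See Corollary \ref{cor-virtual}.

The Herzog--Vasconcelos conjecture (see \cite{MS}) predicts that a derivation module of finite projective dimension is free. A counterexample to \eqref{eqn-lz} says nothing about it, nor about its analogue for injective dimension. Our construction has enough symmetry to refute the latter.

\begin{thm}\label{thm-intro-inj}
There is a normal surface singularity whose complete local ring $A$ is not Gorenstein and satisfies
\[
\HH^1(A|\CC;A)\cong\omega_A\oplus\omega_A .
\]
Thus $\HH^1(A|\CC;A)$ has finite injective dimension and is not free.
\end{thm}

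This is proved as Corollary \ref{cor-inj}.

All three results come from one construction, Theorem \ref{thm-main}. We take the weighted blow-up of a Brieskorn--Hamm complete intersection, cut out finitely many fibers over the exceptional curve, and glue in an explicit local model. This keeps the link and changes the analytic structure. Section 1 shows that it suffices to match local pairs of vector fields to finite order along the curve. Section 2 studies the local model and solves the numerical equations that the matching requires. The gluing is carried out in Section 3, and Section 4 contains the applications.

Two things are not achieved here. We do not decide the Herzog--Vasconcelos conjecture itself. We also do not classify all links for which \eqref{eqn-lz} holds. In particular, homology spheres with three singular fibers, and links which are not Seifert fibered, are not treated.

\section{Derivations and frames near a curve}

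We start by relating Hochschild cohomology to vector fields.

\begin{prop}\label{prop-hh}
Let $A$ be the complete local ring of a normal surface germ $(X,0)$. Then
\[
\HH^1(A|\CC;A)=\Der_{\CC}(A)\cong A\otimes_{\cO_{X,0}}T_{X,0}.
\]
In particular, this module is free if and only if $T_{X,0}$ is free.
\end{prop}
\begin{proof}
Hochschild $1$-cocycles are derivations, and the $1$-coboundaries vanish because $A$ is commutative. A derivation maps $\m^{i+1}$ into $\m^i$, so it is continuous. Hence, after choosing equations for $X$, the modules $T_{X,0}$ and $\Der_{\CC}(A)$ are the kernels of the Jacobian matrix over $\cO_{X,0}$ and over $A$. The claims follow since $\cO_{X,0}\to A$ is faithfully flat.
\end{proof}

By normality, $T_{X,0}$ is the module of germs of holomorphic vector fields on $X\setminus\{0\}$. We shall produce such vector fields on a partial resolution, which is best regarded as an orbifold.

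\begin{dfn}
A \textbf{negative neighborhood} is a two-dimensional complex orbifold $\cY$, together with a compact connected orbifold curve $\cC\subseteq\cY$, such that:
\begin{enumerate}
\item near $\cC$ there are charts $(z,W)$ in which $\cC=\{z=0\}$, and whose groups are cyclic, act diagonally, and act freely away from the origin;
\item the conormal line bundle $L$ of $\cC$ has positive degree.
\end{enumerate}
\end{dfn}

Functions and vector fields on $\cY$ are required to be invariant in each chart. The space underlying $\cY$ has cyclic quotient singularities, and the curve underlying $\cC$ has self-intersection $-\deg L<0$. By Grauert's criterion \cite{Gr}, applied on a resolution, this curve contracts to a normal surface germ $(X,0)$. We call it the \textbf{contraction} of $\cY$.

\begin{dfn}
A \textbf{frame} on an open subset of $\cY$ is a pair of holomorphic vector fields which are linearly independent at each point outside $\cC$. Two frames \textbf{agree to order $M$} if, near $\cC$, one is obtained from the other by a holomorphic matrix congruent to the identity modulo $z^M$.
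\end{dfn}

\begin{lem}\label{lem-lift}
Let $\cC\subseteq\cY$ be a negative neighborhood whose orbifold canonical bundle $K_{\cC}$ is isomorphic to $L^a$, where $a\ge 0$. Suppose that $\cC$ is covered by open subsets of $\cY$ carrying frames, and that these frames agree on overlaps to some order $M>a$. Then the contraction of $\cY$ has free tangent sheaf.
\end{lem}
\begin{proof}
After shrinking $\cY$, the frames generate a locally free subsheaf $\cW\subseteq T_{\cY}$ which equals $T_{\cY}$ outside $\cC$. Let $\cF_i$ be the coherent sheaf, on the underlying space, of invariant sections of $\cW$ that vanish to order at least $i$ along $\cC$. The frames define two global sections of $\cF_0/\cF_M$, and these trivialize $\cW|_{\cC}$. For $i\ge M$, Serre duality on $\cC$ gives
\[
H^1(\cF_i/\cF_{i+1})\cong H^1(\cC,L^i)^2\cong \bigl(H^0(\cC,L^{a-i})^*\bigr)^2=0 .
\]
So the two sections lift to $\varprojlim H^0(\cF_0/\cF_i)$.

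The filtrations $\cF_i$ and $\m^i\cF_0$ are cofinal. By Grauert's comparison theorem \cite[Chapter III]{BS}, this limit is therefore the completion of the module of sections of $\cF_0$ defined near $\cC$. Hence there are two such sections whose restrictions to $\cC$ form a basis of $\cW|_{\cC}$. They form a basis of $\cW$ near $\cC$, so they trivialize the tangent bundle of a punctured neighborhood of $0\in X$. Since $X$ is normal, they are a basis of $T_{X,0}$.
\end{proof}

\section{A local model}

Throughout this section we fix a positive integer $\ell$, and positive numbers $d_1,d_2\in\ell^{-1}\mathbb{Z}$ with $d_1+d_2<1$. Put
\[
\kappa=2+d_1+d_2,\qquad m=\kappa-1,\qquad k_1=\kappa-d_1,\qquad k_2=\kappa-d_2 .
\]
Note that $\kappa$ is not an integer.

On $\CC^2$ with coordinates $(v,w)$ we write $x=v^{\ell}$. Accordingly, $x^{d_i}$ means $v^{\ell d_i}$ and $x\partial_x$ means $\ell^{-1}v\partial_v$. For an integer $n\ge 1$ and a number $y\in\CC^*$, consider the vector fields
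\begin{equation}\label{eqn-model}
\xi=x^{d_1}\bigl((w^n+x)\,x\partial_x+yxw\,\partial_w\bigr),\qquad
\eta=x^{d_2}\bigl(w^{n-1}\,x\partial_x+yx\,\partial_w\bigr).
\end{equation}
The $2$-form
\[
\Omega=y^{-1}x^{-\kappa}\,\frac{dx}{x}\wedge dw
\]
satisfies $\Omega(\xi,\eta)=1$. So $\xi$ and $\eta$ are linearly independent outside the curve $v=0$.

Away from the origin, $\xi$ can be straightened along this curve. To state the result we need six constants:
\begin{equation}\label{eqn-constants}
\begin{aligned}
\sigma&=\frac{(n-1)y}{m},\\
\tau&=\frac{m+2}{2}\,\sigma^2-\frac{ny+m\sigma(1+y)+2m^2\sigma^2}{2(m-1)},\\
p_1&=1+y+k_1\sigma,\\
p_2&=\Bigl(k_1-1-\frac m2\Bigr)\sigma(1+y)+k_1\tau+\frac{k_1(k_1-3)}{2}\,\sigma^2,\\
q_1&=k_2\sigma,\\
q_2&=\frac{ny}{2}+k_2\tau+\frac{k_2(k_2-3)}{2}\,\sigma^2 .
\end{aligned}
\end{equation}

\begin{lem}\label{lem-straighten}
There is a change of coordinates
\[
z=v\,\alpha(x/w^n),\qquad W=w\,\beta(x/w^n),
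\]
where $\alpha,\beta$ are convergent power series with constant term $1$, with the following property. Write $Z=z^{\ell}$, $S=Z/W^n$ and $\theta=Z\partial_Z$. Then
\[
\xi=Z^{d_1}W^n\,P\,\theta,\qquad
\eta=Z^{d_2}W^{n-1}\bigl(Q\,\theta+yS^2P^{-1}\,W\partial_W\bigr),
\]
where $P$ and $Q$ are convergent power series in $S$ of the form
\[
P=1+p_1S+p_2S^2+O(S^3),\qquad Q=1+q_1S+q_2S^2+O(S^3).
\]
\end{lem}
\begin{proof}
Let $g(s)$ be the holomorphic solution of
\[
g'=\frac{yg}{g^n+s},\qquad g(0)=1 .
\]
Define $W$ by $w=Wg(s)$, where $s=x/W^n$. Since $x/w^n=s/g(s)^n$, the variable $s$ is a convergent power series in $x/w^n$. At fixed $W$ we have $\partial w/\partial x=yw/(w^n+x)$, so that $\xi(W)=0$.

The function $h=g^n$ satisfies $h'=nyh/(h+s)$. Let $J=\partial w/\partial W=g-nsg'$. Modulo $s^3$ we find
\begin{align*}
h&\equiv 1+nys-\tfrac12 nys^2,\\
g&\equiv 1+ys-\tfrac12 y\bigl(1+(n-1)y\bigr)s^2,\\
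J&\equiv 1-(n-1)ys+\tfrac12(2n-1)y\bigl(1+(n-1)y\bigr)s^2 .
\end{align*}
It follows that
\begin{equation}\label{eqn-products}
\begin{aligned}
(h+s)J&\equiv 1+(1+y)s-\tfrac12 m\sigma(1+y)s^2,\\
g^{n-1}J=h-sh'&\equiv 1+\tfrac12 nys^2 .
\end{aligned}
\end{equation}

Write $J=\sum_i J_is^i$, and define a convergent series $\varphi(s)$ with constant term $1$ by
\[
\varphi^{-\kappa}=\sum_{i\ge 0}\frac{\kappa}{\kappa-i}\,J_is^i .
\]
Comparing coefficients, and using the identity
\[
(2n-1)y\bigl(1+(n-1)y\bigr)=ny+m\sigma(1+y)+2m^2\sigma^2,
\]
we get $\varphi\equiv 1+\sigma s+\tau s^2$. Put $z=v\varphi^{1/\ell}$, so that $Z=x\varphi$ and $S=s\varphi$. At fixed $W$ we have $x\partial_x(Z^{-\kappa})=-\kappa x^{-\kappa}J$. Therefore
\[
x\partial_x\log Z=\varphi^{\kappa}J,\qquad
\Omega=y^{-1}Z^{-\kappa}\,\frac{dZ}{Z}\wedge dW .
\]
This gives the formula for $\xi$, with $P=(h+s)J\varphi^{k_1}$.

All the data are homogeneous when $x$ has weight $n$ and $w$ has weight $1$. Hence
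\[
\eta=Z^{d_2}W^{n-1}(Q\theta+R\,W\partial_W)
\]
for some power series $Q,R$ in $S$. The equality $\Omega(\xi,\eta)=1$ says that $PR=yS^2$. Now compute $\eta(\log Z)$ in the coordinates $(x,W)$. Since $R=O(s^2)$ and $W\partial_W\log Z=O(s)$, only the $x$-derivative matters modulo $s^3$. We obtain
\[
Q\equiv g^{n-1}J\varphi^{k_2}.
\]

Finally, $s\equiv S-\sigma S^2$. So for any $f=1+f_1s+f_2s^2+\cdots$ and any $k$,
\[
f\varphi^k\equiv 1+(f_1+k\sigma)S+\Bigl(f_2+(k-1)\sigma f_1+k\tau+\tfrac12k(k-3)\sigma^2\Bigr)S^2 .
\]
Applying this to the two series in \eqref{eqn-products} yields the stated coefficients.
\end{proof}

We shall use three of these models together, with $n=1,2,3$ and with parameters $y_1,y_2,y_3$. Fix positive real numbers $\varepsilon_1,\varepsilon_2,\varepsilon_3$ such that
\[
\varepsilon_1+2\varepsilon_2+3\varepsilon_3=d_1 .
\]
If $f$ is a quantity depending on $(n,y)$, we write $f^{(n)}$ for its value at $(n,y_n)$, and we set
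\[
\av{f}=\sum_{n=1}^3\frac{\varepsilon_n}{y_n}\,f^{(n)} .
\]
For example, $\av{ny}=d_1$. The next result is what makes the construction possible.

\begin{prop}\label{prop-numerical}
There are $y_1,y_2,y_3\in\CC^*$ such that $p_1^{(n)}\ne 0$ for $n=1,2,3$, and
\[
\av{p_1^2}=0,\qquad \av{p_1q_1}=0,\qquad \av{p_2}=0,\qquad \av{q_2}=-1 .
\]
\end{prop}
\begin{proof}
Let $y_2,y_3$ be the solution of the linear system
\[
\varepsilon_2(1+y_2)+2\varepsilon_3(1+y_3)=k_1m,\qquad
\varepsilon_2y_2+4\varepsilon_3y_3=-m^2 .
\]
Since $\varepsilon_2+2\varepsilon_3<1<k_1m$, we have
\[
\varepsilon_2y_2=2(k_1m-\varepsilon_2-2\varepsilon_3)+m^2>0 .
\]
Hence $y_2>0$, $y_3<0$ and $p_1^{(2)}>0$. As $\sigma^{(1)}=0$, the system says that, for any choice of $y_1$,
\begin{equation}\label{eqn-basic}
\av{\sigma(1+y)}=k_1,\qquad \av{\sigma^2}=-1 .
\end{equation}
It follows that $\av{p_1\sigma}=0$, and so $\av{p_1q_1}=0$.

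Using \eqref{eqn-constants}, \eqref{eqn-basic} and $d_1=m+1-k_1$, we get
\[
\av{\tau}=-\frac{m+2}{2}-\frac{d_1+mk_1-2m^2}{2(m-1)}=\frac{m-k_1-1}{2}=\frac{d_1-2}{2}.
\]
Since $k_2=d_1+2$, this gives
\begin{align*}
\av{p_2}&=k_1\Bigl(k_1-1-\frac m2+\frac{m-k_1-1}{2}-\frac{k_1-3}{2}\Bigr)=0,\\
\av{q_2}&=\frac{d_1}{2}+k_2\Bigl(\frac{d_1-2}{2}-\frac{k_2-3}{2}\Bigr)=\frac{d_1-k_2}{2}=-1 .
\end{align*}

It remains to choose $y_1$. The equation $\av{p_1\sigma}=0$ reads $\varepsilon_2p_1^{(2)}+2\varepsilon_3p_1^{(3)}=0$. So $p_1^{(3)}\ne0$, and the terms $n=2,3$ of $\av{p_1^2}$ add up to
\[
c=\bigl(\varepsilon_2p_1^{(2)}\bigr)^2\Bigl(\frac1{\varepsilon_2y_2}+\frac1{4\varepsilon_3y_3}\Bigr).
\]
This is nonzero because $\varepsilon_2y_2+4\varepsilon_3y_3\ne0$. Let $y_1$ be a root of
\[
\varepsilon_1(1+y_1)^2+cy_1=0 .
\]
Then $y_1\ne0$, $p_1^{(1)}=1+y_1\ne 0$, and $\av{p_1^2}=0$.
\end{proof}

\section{Regluing Brieskorn--Hamm singularities}

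Let $r\ge3$, and let $e_0,\dots,e_r\ge 2$ be integers with least common multiple $N$. Give the variables $w_0,\dots,w_r$ the degrees $\deg w_j=N/e_j$. Let $I=\{0\}\cup\{4,\dots,r\}$. For $j\in I$, define integers $a_j\ge 0$ and $b_j\in\{0,1\}$ by
\begin{equation}\label{eqn-ab}
2a_0+b_0=2e_0-1,\qquad 2a_j+b_j=e_j-1\quad (j\ge4).
\end{equation}
Thus $a_0=e_0-1$ and $b_0=1$. Put
\[
F_1=w_1w_2^2w_3^3,\qquad F_2=w_2w_3^2\prod_{j\in I}w_j^{b_j},\qquad
\zeta=F_1^{-1}\prod_{j\in I}w_j^{a_j}.
\]

\begin{dfn}
The sequence $(e_0,\dots,e_r)$ is \textbf{admissible} if $e_n\ge 2n+1$ for $n=1,2,3$, and
\[
\deg\zeta>\deg F_1+\max(\deg F_1,\deg F_2).
\]
\end{dfn}

Given distinct numbers $u_1,\dots,u_r\in\CC$, consider the Brieskorn--Hamm complete intersection
\[
V=\{\,w_1^{e_1}+u_1w_0^{e_0}=\dots=w_r^{e_r}+u_rw_0^{e_0}\,\}\subseteq\CC^{r+1}.
\]
It is a normal surface whose only singular point is the origin (see \cite{NR}). Let $\cC$ be the orbifold quotient of $V\setminus\{0\}$ by $\CC^*$. Let $L$ be the line bundle on $\cC$ for which homogeneous functions of degree $i$ are the sections of $L^i$. The total space $\cY_V$ of $L^{-1}$ is a negative neighborhood of $\cC$, and its contraction is $V$.

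At most one coordinate vanishes at any point of $\cC$. There is a rational function $u$ on $\cC$ with
\[
u-u_j=w_j^{e_j}/w_0^{e_0}\qquad (1\le j\le r).
\]
Where no coordinate vanishes, $u$ is a local coordinate on $\cC$. Each $w_j$ has simple zeros in the orbifold charts. At such a zero, $u-u_j$ (or $1/u$, if $j=0$) is the $e_j$-th power of a local coordinate.

The rest of this section is devoted to the following theorem.

\begin{thm}\label{thm-main}
Let $(e_0,\dots,e_r)$ be admissible. Then there are distinct $u_1,u_2,u_3\in\CC$ with the following property. For any $u_4,\dots,u_r$ such that all the $u_j$ are distinct, the curve $\cC$ has a negative neighborhood $\cY$ with conormal bundle $L$, whose contraction $X$ has free tangent sheaf. The germs $X$ and $V$ have the same resolution graph. In particular $X$ is singular, and its oriented link is that of $V$.
\end{thm}

We first fix the parameters. Set
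\[
\ell=\deg\zeta,\qquad d_i=\frac{\deg F_i}{\ell},\qquad \varepsilon_n=\frac{\deg w_n}{\ell}.
\]
Then $\varepsilon_1+2\varepsilon_2+3\varepsilon_3=d_1$, and admissibility gives
\begin{equation}\label{eqn-small}
d_1+d_2<1,\qquad 2d_1<1 .
\end{equation}
So Section 2 applies. Choose $y_1,y_2,y_3$ as in Proposition \ref{prop-numerical}, and let
\[
\rho_n=\varepsilon_n\bigl(p_1^{(n)}\bigr)^2/y_n .
\]
These three numbers are nonzero and their sum is zero. Take
\[
u_1=0,\qquad u_2=\rho_3,\qquad u_3=-\rho_2 .
\]
These points are distinct, and $\sum\rho_nu_n=0$. Hence a triple $(c_1,c_2,c_3)$ is the list of values at $u_1,u_2,u_3$ of a polynomial of degree $\le1$ if and only if $\sum\rho_nc_n=0$. Since $\av{p_2}=\av{p_1q_1}=0$, there are polynomials $p,q$ of degree $\le1$ such that
\begin{equation}\label{eqn-interp}
p(u_n)=\bigl(p_2/p_1^2\bigr)^{(n)},\qquad q(u_n)=\bigl(q_1/p_1\bigr)^{(n)}\qquad(n=1,2,3).
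\end{equation}

Let $\theta$ be $\ell^{-1}$ times the Euler vector field of $V$, and consider the $1$-forms
\[
\omega=\sum_{n=1}^3\frac{\bigl(p_1^{(n)}\bigr)^2}{y_n}\,\frac{dw_n}{w_n},\qquad
\vartheta=-\sum_{n=1}^3\frac{q_2^{(n)}}{y_n}\,\frac{dw_n}{w_n}.
\]
The two remaining equations of Proposition \ref{prop-numerical} say that
\[
\omega(\theta)=0,\qquad \vartheta(\theta)=1 .
\]
Moreover, because $\sum\rho_n=\sum\rho_nu_n=0$, there is a constant $c\ne 0$ with
\begin{equation}\label{eqn-omega}
\omega=\frac{\ell}{N}\sum_{n=1}^3\frac{\rho_n\,du}{u-u_n}=\frac{c\,du}{(u-u_1)(u-u_2)(u-u_3)} .
\end{equation}
Let $D$ be the meromorphic vector field defined by $\omega(D)=1$ and $\vartheta(D)=0$. Put
\[
P_0=1+\zeta+p(u)\zeta^2,
\]
and
\[
\xi_0=F_1P_0\,\theta,\qquad \eta_0=F_2\bigl((1+q(u)\zeta)\,\theta+\zeta^2P_0^{-1}D\bigr).
\]
Denote by $B\subseteq\cC$ the finite set where $w_1w_2w_3=0$.

\begin{lem}\label{lem-outer}
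The pair $(\xi_0,\eta_0)$ is a frame on a neighborhood of $\cC\setminus B$ in $\cY_V$. Furthermore, $K_{\cC}\cong L^{\ell\kappa}$.
\end{lem}
\begin{proof}
By \eqref{eqn-omega}, in orbifold charts the form $\omega$ has simple poles on $B$. It vanishes to order $2e_0-1$ where $w_0=0$, and to order $e_j-1$ where $w_j=0$ with $j\ge4$. It has no other zeros or poles. By \eqref{eqn-ab}, the meromorphic section $F_1F_2\zeta^2$ of $L^{\ell\kappa}$ has the same divisor. This proves the second claim.

The functions $p(u)$ and $q(u)$ have poles only where $w_0=0$, and of order at most $e_0$. At those points $\zeta^2$ vanishes to order $2e_0-2\ge e_0$, and $F_2\zeta$ vanishes to order $e_0$. So $P_0$ and $F_2(1+q(u)\zeta)$ are holomorphic over $\cC\setminus B$, and $P_0=1$ on $\cC\setminus B$.

Near a point of $\cC\setminus B$, take a chart $(z,W)$ with $z$ linear on the fibers and $W$ a coordinate on $\cC$. Then
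\[
\vartheta=\ell\,\frac{dz}{z}+f(W)\,dW,\qquad \omega=g(W)\,dW,
\]
with $f$ and $g$ holomorphic. Hence $D=g^{-1}(\partial_W-f\theta)$. By the first paragraph, $F_2\zeta^2/g$ is a unit times a positive power of $z$. The same is true of $F_1$. Thus $\xi_0$ and $\eta_0$ are holomorphic, and they are linearly independent where $z\neq0$.
\end{proof}

Next we look at a point $b\in B$. Say $w_n(b)=0$, and write $e=e_n$ and $y=y_n$. We drop the superscript $(n)$.

An orbifold chart of $\cY_V$ at $b$ is given by a root $z_0$ of $w_0$ of degree $1$, and by $W_0=w_n/z_0^{\deg w_n}$. In it $u-u_n=W_0^e$, and for $j\ne n$ the function $w_j/z_0^{\deg w_j}$ is a unit of $\CC\{W_0^e\}$. Multiplying first $W_0$, and then $z_0$, by suitable units of $\CC\{W_0^e\}$, we obtain a chart $(z,W)$ in which
\begin{equation}\label{eqn-chart}
\omega=\frac{p_1^2}{y}\,\frac{dW}{W},\qquad \zeta=p_1S .
\end{equation}
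Here, as before, $Z=z^\ell$ and $S=Z/W^n$. In this chart $\theta=Z\partial_Z$, and
\begin{equation}\label{eqn-chart2}
\begin{gathered}
F_1=\lambda_1Z^{d_1}W^n,\qquad F_2=\lambda_2Z^{d_2}W^{n-1},\\
\vartheta=\frac{dZ}{Z}-\Bigl(\frac{q_2}{y}+O(W^e)\Bigr)\frac{dW}{W},
\end{gathered}
\end{equation}
where $\lambda_1,\lambda_2$ are units of $\CC\{W^e\}$.

The group $\Gamma_b$ of the chart acts diagonally on $(z,W)$. It fixes $W^e$, $\zeta$, $F_1$ and $F_2$, so it fixes $S$, $Z^{d_1}W^n$ and $Z^{d_2}W^{n-1}$. Let $\Gamma_b$ act on the plane with coordinates $(v,w)$ by the same characters. Then the vector fields $\xi,\eta$ of \eqref{eqn-model} are invariant, and the change of coordinates of Lemma \ref{lem-straighten} is equivariant. Near a small annulus around $b$ in $\cC$, we use this change of coordinates to identify the two charts.

Set
\[
M=\ell\cdot\min(3,\;3+d_2-d_1).
\]
By \eqref{eqn-small} we have $M>\ell\kappa$.

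\begin{lem}\label{lem-inner}
There is a $\Gamma_b$-invariant frame $(\xi_b,\eta_b)$, defined near the origin of the $(v,w)$-plane, which agrees with $(\xi_0,\eta_0)$ to order $M$ along every sufficiently small annulus around $b$.
\end{lem}
\begin{proof}
By \eqref{eqn-chart} and \eqref{eqn-chart2},
\[
\zeta^2D=S^2\bigl(yW\partial_W+(q_2+O(W^e))\,\theta\bigr).
\]
Hence
\[
\xi_0=\lambda_1Z^{d_1}W^nP_0\,\theta,\qquad
\eta_0=\lambda_2Z^{d_2}W^{n-1}\bigl(Q_0\,\theta+yS^2P_0^{-1}\,W\partial_W\bigr),
\]
where $P_0,Q_0\in\CC\{W,S\}$. By \eqref{eqn-interp}, these series are congruent to the series $P,Q$ of Lemma \ref{lem-straighten} modulo the ideal
\[
\mathfrak{j}=(W^eS,\;S^3).
\]
Comparing with that lemma, we find $(\xi_0,\eta_0)=(\xi,\eta)\,G$, where
\[
G=\begin{pmatrix}
\lambda_1P_0/P & \lambda_2Z^{d_2-d_1}W^{-1}\,(Q_0/P-Q/P_0)\\
0&\lambda_2P/P_0
\end{pmatrix}.
\]

Let $t=x/w^n$. The ratios $W/w$, $z/v$ and $S/t$ are power series in $t$ with constant term $1$. It follows that
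\[
\CC\{W,S\}=\CC\{w,t\},\qquad \mathfrak{j}=(w^et,\;t^3),\qquad \lambda_i(W)-\lambda_i(w)\in\mathfrak{j}.
\]
So the diagonal entries of $G$ lie in $\lambda_i(w)+\mathfrak{j}$, and the upper right entry lies in $x^{d_2-d_1}w^{-1}\mathfrak{j}$.

Every element of $\mathfrak{j}$ has the form
\[
f_1(w)\,w^{e-n}x+f_2(w)\,w^{e-2n}x^2+O(x^3),
\]
with $f_1,f_2$ holomorphic at $w=0$. Now $e\ge 2n+1$ and $1+d_2-d_1>0$. Therefore $G$ is a power series in $v$, and its coefficients in degrees less than $M$ are holomorphic at $w=0$.

Let $G_b$ be the sum of these terms. This matrix is $\Gamma_b$-invariant. On $v=0$ it is diagonal with entries $\lambda_1(w),\lambda_2(w)$, so it is invertible near the origin. The frame $(\xi_b,\eta_b)=(\xi,\eta)\,G_b$ has the required property, since $G_b^{-1}G\equiv 1$ modulo $v^M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Choose a small $\delta>0$. For each $b\in B$, remove from $\cY_V$ the part lying over the disc $|W|\le\delta$. In its place, glue the quotient by $\Gamma_b$ of a neighborhood of $\{v=0,\ |w|<2\delta\}$, using the change of coordinates of Lemma \ref{lem-straighten}. The gluing map is biholomorphic near the closed annulus $\delta\le |w|\le2\delta$ of the curve, and it is the identity on that annulus. After shrinking around $\cC$, we obtain a Hausdorff orbifold $\cY$ containing $\cC$. Since $z/v=1$ on $\cC$, the conormal bundle is still $L$.

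By Lemmas \ref{lem-outer} and \ref{lem-inner}, the curve $\cC$ is covered by open sets carrying frames which agree to order $M>\ell\kappa$, and $K_{\cC}\cong L^{\ell\kappa}$. Lemma \ref{lem-lift} shows that the contraction $X$ has free tangent sheaf.

The spaces underlying $\cY$ and $\cY_V$ contain the same curve with the same self-intersection. They have the same cyclic quotient singularities along it, and the curve passes through each of them in the same way. Resolving these singularities gives the same weighted graph for $X$ and $V$. This graph determines the oriented link, and it determines whether the contracted point is smooth.
\end{proof}

\begin{rem}
By Artin's theorem \cite[Theorem 3.8]{Ar}, the complete local ring of $X$ is also that of a point on a normal affine algebraic surface. The proof of Proposition \ref{prop-hh} shows that this surface has free tangent sheaf near that point. So all our examples have algebraic models. They are Gorenstein, because $\omega_X$ is dual to $\det T_X$. By \cite{Ho,Ka}, they are neither graded nor complete intersections.
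\end{rem}

\section{Links and injective dimension}

In this last section we deduce the results stated in the introduction.

\begin{cor}\label{cor-spheres}
Let $\Sigma$ be a Seifert fibered integral homology sphere with $s$ singular fibers. Suppose that $s\ge7$, or that at least four singular fibers have order $\ge20$ and none has order $2$. Then $\Sigma$, suitably oriented, is the link of a normal surface singularity with $\HH^1(A|\CC;A)\cong A^2$. There are pairwise non-isomorphic such $\CC$-algebras indexed by a dense open subset of $\CC^{s-4}$.
\end{cor}
\begin{proof}
Put $r=s-1$. The orders $e_0,\dots,e_r$ of the singular fibers are pairwise coprime, and $\Sigma$ with one of its orientations is the link of $V$ \cite{NR}. We check that the orders can be numbered so as to be admissible.

Suppose first that $e_0,\dots,e_3\ge20$ and that all $e_j\ge3$. Then $a_j\ge b_j$ for $j\ge4$, and
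\[
\frac{\deg F_1}{N}\le\frac{6}{20},\qquad
\frac{\deg F_2}{N}\le\frac{4}{20}+\sum_{j\ge4}\frac{b_j}{e_j},\qquad
\frac{\deg\zeta}{N}\ge\frac{13}{20}+\sum_{j\ge4}\frac{a_j}{e_j}.
\]
So the sequence is admissible.

Suppose now that $s\ge7$. By coprimality, the $i$-th smallest order is at least the $i$-th prime. Call the three largest orders $e_1<e_2<e_3$. Then $e_1\ge11$, $e_2\ge13$ and $e_3\ge17$. At most one of the remaining orders is even, so we may number them with $e_4,\dots,e_r$ odd. There are at least three of these odd orders, and they are distinct. Hence
\begin{gather*}
\frac{\deg F_1}{N}\le\frac1{11}+\frac2{13}+\frac3{17}<0.43,\qquad
\frac{\deg F_2}{N}\le\frac1{13}+\frac2{17}+\frac12<0.70,\\
\frac{\deg\zeta}{N}>\frac12+\frac13+\frac25+\frac37-0.43>1.23 .
\end{gather*}
Again the sequence is admissible.

Theorem \ref{thm-main} and Proposition \ref{prop-hh} now give the first claim. For the second, note that in the coprime case $u$ identifies the curve underlying $\cC$ with $\mathbb{P}^1$. This is the central curve of the minimal good resolution of $\operatorname{Spec}A$. The chains attached to it at $\infty,u_1,\dots,u_r$ have the distinct determinants $e_0,\dots,e_r$. So the $\CC$-algebra $A$ determines this ordered configuration of points up to projective equivalence. Since $\infty,u_1,u_2,u_3$ are fixed, $A$ determines $(u_4,\dots,u_r)\in\CC^{s-4}$.
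\end{proof}

In the next result, covers are unramified and carry the induced orientation.

\begin{cor}\label{cor-virtual}
Let $V$ be any weighted homogeneous normal surface singularity, with oriented link $\Sigma$. Some finite cover of $\Sigma$ is the oriented link of a singular normal surface germ with free $\HH^1(A|\CC;A)$ if and only if $V$ is not log canonical.
\end{cor}
\begin{proof}
A finite cover of the link of a normal surface germ is the link of a normal germ which is finite over it and \'etale outside the base point. Freeness of the tangent sheaf passes to such a cover. So does log canonicity \cite[Proposition 5.20]{KM}.

Suppose that $V$ is log canonical, and that the oriented link of $X$ covers $\Sigma$. Then $X$ has the same oriented link as a log canonical germ. By Neumann's theorem \cite{Ne}, the oriented link determines the graph of the minimal good resolution. The graph determines the discrepancies, so $X$ is log canonical. If $T_X$ is free, then $X$ is smooth by \cite{Dr,GK}.

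Suppose that $V$ is not log canonical. Let $\chi$ be the orbifold Euler characteristic of the base of the Seifert fibration of $\Sigma$, and let $-\epsilon<0$ be the Euler number. The exceptional curve of the weighted blow-up of $V$ has log discrepancy $\chi/\epsilon$. The blow-up together with this curve is a log canonical pair, so we must have $\chi<0$. The base orbifold is therefore finitely covered by a surface of genus $g\ge2$. Hence $\Sigma$ is finitely covered by a circle bundle of negative Euler number over that surface.

Let $X_0$ be any singularity provided by Theorem \ref{thm-main}. Since $\deg K_{\cC}>0$, its link is also finitely covered by such a bundle, over a surface of some genus $g_0\ge2$.

Both surfaces are covered by the surface of genus $(g-1)(g_0-1)+1$. Over a fixed surface, every circle bundle of negative Euler number is covered fiberwise by the bundle of Euler number $-1$. So $\Sigma$ and the link of $X_0$ have a common finite cover. The corresponding cover of $X_0$ has free tangent sheaf. It is singular because its link is not a sphere.
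\end{proof}

\begin{cor}\label{cor-inj}
There is a normal surface singularity whose complete local ring $A$ is not Gorenstein, and for which $\HH^1(A|\CC;A)\cong\omega_A\oplus\omega_A$. This module has finite injective dimension and is not free.
\end{cor}
\begin{proof}
Take $r=5$ and $e_0=\dots=e_5=18$. All the variables have degree $1$, and
\[
\deg F_1=\deg F_2=6,\qquad \ell=27 .
\]
So the sequence is admissible.

Let the group $\mu_9$ act on $V$ by scalars. In the charts of Section 3, an element $\gamma$ acts by $(z,W)\mapsto(\gamma z,W)$. Let it act on the glued charts by $(v,w)\mapsto(\gamma v,w)$. Since $9$ divides $\ell$, the functions $x$, $Z$ and $\zeta$ are invariant. Since $d_1=d_2$, the matrices $G$ and $G_b$ are invariant too. Thus $\mu_9$ acts on $\cY$, freely outside $\cC$, and $\gamma^*$ multiplies every member of every local frame by $\gamma^6$.

Project the two sections found in the proof of Lemma \ref{lem-lift} to the eigenspace of this character. This does not change their restrictions to $\cC$. So $T_X$ has a basis $\xi',\eta'$ on which $\gamma^*$ acts by $\gamma^6$. On the dual $2$-form $\Omega'$ it acts by $\gamma^{-12}$.

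Let $\bar X=X/\mu_9$, and let $E$ be the $\cO_{\bar X,0}$-module of germs $f$ on $X$ with $\gamma^*f=\gamma^3f$ for all $\gamma\in\mu_9$. A vector field $f_1\xi'+f_2\eta'$ is invariant exactly when $f_1,f_2\in E$. A form $f\Omega'$ is invariant exactly when $f\in E$. As the action is free outside the origin, we get
\[
T_{\bar X,0}\cong E\oplus E,\qquad \omega_{\bar X,0}\cong E .
\]

If $E$ were free, a generator would have no zeros on $X\setminus\{0\}$, and so it would be a unit. This is impossible, since every element of $E$ vanishes at the origin. Hence $\bar X$ is not Gorenstein.

The complete local ring $A$ of $\bar X$ is normal of dimension two, so it is Cohen--Macaulay, and $\omega_A$ has finite injective dimension. Proposition \ref{prop-hh} completes the proof.
\end{proof}

\begin{thebibliography}{Sh2}

\bibitem[Ar]{Ar} M. Artin, Algebraic approximation of structures over complete local rings, Publ. Math. IH\'ES 36 (1969), 23--58.

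\bibitem[AI]{AI} L. L. Avramov and S. Iyengar, Gaps in Hochschild cohomology imply smoothness for commutative algebras, Math. Res. Lett. 12 (2005), 789--804.

\bibitem[BS]{BS} C. B\u{a}nic\u{a} and O. St\u{a}n\u{a}\c{s}il\u{a}, \emph{Algebraic methods in the global theory of complex spaces}, Wiley, 1976.

\bibitem[BG]{BG} H. Bergner and P. Graf, The Lipman--Zariski conjecture in genus one higher, arXiv:1901.06009.

\bibitem[Co]{Co} M. Corr\^ea, Foliations and free tangent sheaves, arXiv:2611.41117.

\bibitem[Dr]{Dr} S. Druel, The Zariski--Lipman conjecture for log canonical spaces, Bull. Lond. Math. Soc. 46 (2014), 827--835.

\bibitem[Fl]{Fl} H. Flenner, Extendability of differential forms on non-isolated singularities, Invent. Math. 94 (1988), 317--326.

\bibitem[GK]{GK} P. Graf and S. J. Kov\'acs, An optimal extension theorem for 1-forms and the Lipman--Zariski conjecture, Doc. Math. 19 (2014), 815--830.

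\bibitem[Gr]{Gr} H. Grauert, \"Uber Modifikationen und exzeptionelle analytische Mengen, Math. Ann. 146 (1962), 331--368.

\bibitem[Ho]{Ho} M. Hochster, The Zariski--Lipman conjecture in the graded case, J. Algebra 47 (1977), 411--424.

\bibitem[Ka]{Ka} R. K\"allstr\"om, The Zariski--Lipman conjecture for complete intersections, J. Algebra 337 (2011), 169--180.

\bibitem[KM]{KM} J. Koll\'ar and S. Mori, \emph{Birational geometry of algebraic varieties}, Cambridge University Press, 1998.

\bibitem[Li]{Li} J. Lipman, Free derivation modules on algebraic varieties, Amer. J. Math. 87 (1965), 874--898.

\bibitem[MS]{MS} C. B. Miranda-Neto and T. S. Souza, A generalization of Maloo's theorem on freeness of derivation modules, Pacific J. Math. 302 (2019), no. 2.

\bibitem[Ne]{Ne} W. D. Neumann, A calculus for plumbing applied to the topology of complex surface singularities and degenerating complex curves, Trans. Amer. Math. Soc. 268 (1981), 299--344.

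\bibitem[NR]{NR} W. D. Neumann and F. Raymond, Seifert manifolds, plumbing, $\mu$-invariant and orientation reversing maps, in \emph{Algebraic and geometric topology}, Lecture Notes in Math. 664, Springer, 1978, 163--196.

\bibitem[OA]{OA} OpenAI, A singular normal affine surface with free tangent sheaf, preprint, 23 September 2026, github.com/openai/math.

\bibitem[Sh1]{Sh1} L. Shaul, Derived Hochschild functors over commutative adic algebras, arXiv:1307.5658.

\bibitem[Sh2]{Sh2} L. Shaul, Hochschild cohomology commutes with adic completion, arXiv:1505.04172.

\bibitem[SS]{SS} D. van Straten and J. Steenbrink, Extendability of holomorphic differential forms near isolated hypersurface singularities, Abh. Math. Sem. Univ. Hamburg 55 (1985), 97--110.

\end{thebibliography}

\end{document}
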